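\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\kat}{\mathcal C}
\newcommand{\KK}{\mathbb K}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gd}{gd}
\newcommand{\Vect}{\mathrm{Vec}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}

\newtheorem{satz}{Proposition}
\newtheorem{lemma}[satz]{Lemma}
\newtheorem{kor}[satz]{Corollary}
\newtheorem{theo}[satz]{Theorem}
\theoremstyle{definition}
\newtheorem{de}{Definition}
\newtheorem{bem}{Remark}
\title{Weak Quasi Hopf Algebras and the\\ Growth of Tensor Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
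A braided tensor category is the representation category of a weak quasi Hopf
algebra if and only if it has moderate growth. Neither semisimplicity nor
rationality is assumed. For tensor categories without a braiding we give a
necessary and sufficient condition on the Grothendieck ring. We construct a
finitely generated tensor category of moderate growth over $\CC$ which violates
this condition, so the braiding cannot be omitted.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Mack and Schomerus \cite{ms} introduced weak quasi Hopf algebras to describe
truncated tensor products. The unit object is still the ground field, but the
product of two representations is only a subspace of their product as vector
spaces. H\"aring \cite{haring}, extending a theorem of Majid \cite{majid},
obtained every rational semisimple rigid braided category in this way.
In this paper we determine all tensor categories which can be so obtained.

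There is one obvious restriction. If $X$ is a finite dimensional representation,
then $X^{\otimes n}$ has length at most $(\dim X)^n$. The category must therefore
have moderate growth, which is also the condition in Deligne's theorem on
symmetric categories \cite{del02}. We prove that \emph{for braided tensor
categories moderate growth is sufficient} (theorem \ref{main}). The category
need not be semisimple or finitely generated, and the characteristic is
arbitrary. The dimensions of the representations can be kept within a factor $3$
of a lower bound which holds for every realization. When the category is
infinite the algebra is profinite, as is usual in Tannaka duality.

The proof has two steps. First we show that any tensor category with a weak
dimension function, that is a positive, duality invariant, submultiplicative
functional on its Grothendieck ring, has a weak quasi tensor functor to vector
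spaces. Then we show that in a braided category the exponential growth rate of
the length of tensor powers is such a function.

The first step does not use a braiding, and one may hope that moderate growth is
always sufficient. This is false. \emph{There is a tensor category over $\CC$
which has moderate growth, is generated by one object, and is not the
representation category of any weak quasi Hopf algebra} (theorem \ref{counter}).
Its Grothendieck ring has no positive submultiplicative functional at all, and
in particular no positive character.

The closest earlier results are the following. Ciamprone, Giannone and Pinzari
\cite{cgp} develop H\"aring's reconstruction for semisimple categories which may
be infinite and need not be braided, provided a weak dimension function is
given. Etingof and Ostrik \cite{eo} realize finite tensor categories with
integral Frobenius--Perron dimensions by quasi Hopf algebras, and we follow their
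idea of comparing exact functors on irreducible objects. Their proposition 2.7
realizes every finite tensor category by a weak quasi Hopf algebra in a wider
sense: as for Hayashi's face algebras \cite{hayashi}, the unit object is there a
separable algebra instead of the ground field. Further sources are named where
they are used.

\section{Tensor Categories}

\subsection{Definitions}

Let $\KK$ be a field and $\Vect$ the category of finite dimensional $\KK$-vector
spaces. All functors are $\KK$-linear in each variable.

A {\bf tensor category} $\kat$ is an essentially small $\KK$-linear abelian
category with finite dimensional spaces $\Mor(X,Y)$ and objects of finite length
$\ell(X)$, together with a bilinear monoidal structure for which the unit $\one$
is irreducible (simple) and all objects have left and right duals. The term does
not imply a braiding. As in \cite{haring} we require $\End(L)=\KK$ for
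irreducible $L$, which is automatic if $\KK$ is algebraically closed. We take
$\kat$ to be strict, fix a set $\nabla\ni\one$ of representatives of the
irreducible objects, and write $\ev_X:X^*\otimes X\to\one$ and
$\coev_X:\one\to X\otimes X^*$.

We use some standard facts from \cite[chapters 1, 4, 8]{egno}. Tensoring with a
nonzero object is exact and faithful. In a braided category $X^{**}\cong X$. By
Takeuchi's theorem the abelian category $\kat$ is equivalent to the category of
finite dimensional comodules over a coalgebra. It is therefore a directed union
of full subcategories, closed under subquotients, each of which is the category
of finite dimensional modules over a finite dimensional algebra.

Induction on the length gives
\begin{equation}\label{basic}
\ell(X\otimes Y)\ge\ell(X)\ell(Y),\qquad \dim\Mor(X,Y)\le\ell(X)\ell(Y).
\end{equation}
By Fekete's lemma the {\bf growth dimension} \cite{ceo1}
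\[
\gd(X):=\lim_{n\to\infty}\ell(X^{\otimes n})^{1/n}
=\sup_{n\ge1}\ell(X^{\otimes n})^{1/n}\in[0,\infty]
\]
exists. The category has {\bf moderate growth} if $\gd(X)<\infty$ for all $X$.

\subsection{Weak Tensor Functors}

A {\bf weak quasi tensor functor} on $\kat$ is an exact faithful functor
$F:\kat\to\Vect$ with $F(\one)=\KK$, together with natural maps
\[
c_{X,Y}:F(X)\otimes F(Y)\to F(X\otimes Y),\qquad
s_{X,Y}:F(X\otimes Y)\to F(X)\otimes F(Y)
\]
satisfying $c_{X,Y}s_{X,Y}=\id$ and $c_{X,\one}=c_{\one,X}=\id$, and a natural
isomorphism $d_X:F(X)^*\to F(X^*)$. No compatibility with associativity is
required. We call $F$ {\bf nondegenerate} if for every irreducible $L$ the
bilinear form $F(\ev_L)c_{L^*,L}$ and the tensor $s_{L,L^*}F(\coev_L)$ are
nondegenerate.

\begin{de}
A {\bf weak dimension function} is a real valued function $D$ on the objects of
$\kat$ which is additive on short exact sequences, is positive on nonzero
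objects, and satisfies
\[
D(\one)=1,\qquad D(X^*)=D(X),\qquad D(X\otimes Y)\le D(X)D(Y).
\]
It is a {\bf dimension function} if equality always holds.
\end{de}

In contrast to \cite{haring} we do not ask for integer values. For irreducible
$L$ we have $D(L)^2\ge D(L\otimes L^*)\ge D(\one)=1$. Hence
$\ell(X^{\otimes n})\le D(X)^n$, that is
\begin{equation}\label{lower}
\gd(X)\le D(X).
\end{equation}

\subsection{Construction of Weak Quasi Tensor Functors}

The following lemma takes the place of semisimplicity.

\begin{lemma}\label{lift}
Let $F,F'$ be two functors to $\Vect$, both defined on $\kat$, on $\kat^{op}$ or
on $\kat\times\kat$, and exact in each variable. Every family of linear maps
between their values on $\nabla$ (respectively $\nabla\times\nabla$) extends to a
natural transformation $F\to F'$. If all maps of the family are bijective, then
every extension is an isomorphism.
\end{lemma}
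\begin{proof}
The last claim follows from the five lemma. We prove the first for two
variables; the case of one variable is simpler.

Restrict to the modules over one of the finite dimensional algebras $A$ above.
By right exactness $F(X,Y)=M\otimes_{A\otimes A}(X\otimes_\KK Y)$ with
$M=F(A,A)$. If $P,Q$ are projective resolutions of $X,Y$, then the total complex
of $F(P,Q)$ resolves $F(X,Y)$. Thus $\Tor_1^{A\otimes A}(M,X\otimes_\KK Y)=0$.
Every irreducible $A\otimes A$-module has the form $L\otimes_\KK L'$, so $M$ is
projective. The given family is the same as a module map from
$M/\operatorname{rad}M$ to $M'/\operatorname{rad}M'$, where $M'=F'(A,A)$. It
lifts to a map $M\to M'$.

For each $A$ the extensions therefore form a nonempty finite dimensional affine
space, and the restriction maps are affine. By linear compactness the inverse
limit of these spaces is nonempty.
\end{proof}

\begin{satz}\label{functor}
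Let $D$ be a weak dimension function on a tensor category $\kat$.
\begin{enumerate}
\item There is an integer valued weak dimension function $D'$ with
$D\le D'\le3D$.
\item If $D$ is integer valued, there is a nondegenerate weak quasi tensor
functor $F$ with $\dim F(X)=D(X)$ for all $X$.
\end{enumerate}
\end{satz}
\begin{proof}
1. We rescale and round, as is done in \cite{cgp}. Put $D'(\one)=1$ and
$D'(L)=\lceil2D(L)\rceil$ for the other $L\in\nabla$, and extend additively.
Since $D(L)\ge1$ we have $D\le D'\le3D$. For irreducible $L,L'\ne\one$ this gives
$D'(L\otimes L')\le3D(L)D(L')\le D'(L)D'(L')$. The inequality is trivial if one
factor is $\one$, and it extends to all objects by additivity.

2. Let $E$ be the injective hull of $\bigoplus_{L\in\nabla}L^{\oplus D(L)}$ in the
category of all comodules and put $F(X)=\Mor(X,E)^*$. This functor is exact and
$\dim F(L)=D(L)$. Hence $\dim F=D$ and $F$ is faithful. Identify $F(\one)$ with
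$\KK$. Since $D(L^*)=D(L)$, lemma \ref{lift} provides $d$.

For $L,L'\in\nabla$ choose a surjection $c_{L,L'}$ and a section $s_{L,L'}$,
taking identities if $L$ or $L'$ is $\one$. For a given pair, nondegeneracy
concerns at most one form $\lambda$ on $F(L)\otimes F(L')$ and at most one tensor
$\gamma$ in this space, and they are nonzero. Replacing $(c,s)$ by
$(cg^{-1},gs)$ with $g\in GL(F(L)\otimes F(L'))$ moves $(\lambda,\gamma)$ to any
pair of nonzero elements with the same value $\lambda(\gamma)$. Invertible
matrices of size at least $2$ can have any trace, so both can be made
nondegenerate. If $D(L)=1$ they are nondegenerate already.

Extend $c$ and $s$ to natural transformations by lemma \ref{lift}. Then $cs$ is
invertible, and after replacing $s$ by $s(cs)^{-1}$ we have $cs=\id$. Likewise
$a_X=c_{X,\one}$ and $b_X=c_{\one,X}$ are automorphisms of $F$ with
$a_\one=b_\one=\id$. Replace $c$ by $c(a^{-1}\otimes b^{-1})$ and $s$ by
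$(a\otimes b)s$. Now the unit conditions hold, and nothing has changed on
irreducible objects.
\end{proof}

\subsection{Dimension functions on braided categories}

It remains to find a weak dimension function. In this subsection $\kat$ is
braided. The next lemma compares lengths with the action of the braid group.
Comparisons of this kind for symmetric groups are made in \cite{del02} and
\cite[section 4]{ceo1}, and linear independence of permutation braids is the main
tool of \cite{ep}.

Let $u_r(n)$ be the number of permutations in $S_n$ which are unions of $r$
increasing subsequences, or equivalently have no decreasing subsequence of length
$r+1$. We use Regev's result \cite{regev} that $\lim_n u_r(n)^{1/n}=r^2$.

\begin{lemma}\label{end}
For every $X$ we have
$\gd(X)=\lim_n\big(\dim\End(X^{\otimes n})\big)^{1/2n}$.
\end{lemma}
\begin{proof}
We first show that $\dim\End(W^{\otimes n})\ge u_r(n)$ if $\ell(W)=r\ge1$. A
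composition series of $W$ with factors $L_1,\dots,L_r$ gives a filtration of
$W^{\otimes n}$ by total degree. The associated graded object is the direct sum
of the nonzero objects $L_a=L_{a(1)}\otimes\dots\otimes L_{a(n)}$, where $a$ runs
over the colourings $\{1,\dots,n\}\to\{1,\dots,r\}$. For $\pi\in S_n$ let
$T_\pi\in\End(W^{\otimes n})$ be the action of a braid lifting $\pi$. By
naturality $T_\pi$ preserves the filtration and induces isomorphisms
$L_a\to L_{a\pi^{-1}}$.

Suppose $\sum\lambda_\pi T_\pi=0$ is a nontrivial relation among the permutations
counted by $u_r(n)$. Among those with $\lambda_\pi\ne0$ choose $\pi$ with the most
inversions, and choose $a$ such that $\pi$ increases on each colour class. Any
other $\pi'$ with $a\pi'^{-1}=a\pi^{-1}$ has more inversions than $\pi$. Indeed,
it is turned into $\pi$ by exchanging inverted pairs inside colour classes, and
each exchange lowers the number of inversions. So the component
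$L_a\to L_{a\pi^{-1}}$ of the relation is $\lambda_\pi$ times an isomorphism, a
contradiction.

Now let $X\neq0$ and take $W=X^{\otimes m}$. Since $\dim\End(X^{\otimes n})$ is
nondecreasing in $n$, the lower limit of our sequence is at least
$\ell(X^{\otimes m})^{1/m}$ for every $m$. By (\ref{basic}) each of its terms is at
most $\gd(X)$.
\end{proof}

For symmetric categories the following statement was conjectured in
\cite[conjecture 8.1.7]{ceo2}; the Frobenius exact symmetric case is treated in
\cite{ceo1}.

\begin{satz}\label{gd}
On a braided tensor category of moderate growth, $\gd$ is a dimension function.
\end{satz}
\begin{proof}
Clearly $\gd(\one)=1$, $\gd(X^*)=\gd(X)$, and $\gd(X)\ge1$ for $X\ne0$. By duality
and the braiding, both $\End(U\otimes U^*)$ and $\End(U\otimes U)$ are isomorphic
to $\Mor(\one,U\otimes U\otimes U^*\otimes U^*)$. Taking $U=X^{\otimes n}$ and
applying lemma \ref{end} gives $\gd(X\otimes X^*)=\gd(X)^2$. Therefore
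\begin{align*}
\dim\End\big((X\otimes Y)^{\otimes n}\big)
&=\dim\Mor\big((X\otimes X^*)^{\otimes n},(Y\otimes Y^*)^{\otimes n}\big)\\
&\le\gd(X)^{2n}\gd(Y)^{2n}.
\end{align*}
By lemma \ref{end} again, $\gd(X\otimes Y)\le\gd(X)\gd(Y)$. The opposite
inequality follows from (\ref{basic}).

Let $Z$ be an extension of nonzero objects $X$ and $Y$. Then
\[
\ell(Z^{\otimes n})=\sum_i\binom ni\ell\big(X^{\otimes i}\otimes Y^{\otimes(n-i)}\big).
\]
The length on the right is at most $\gd(X)^i\gd(Y)^{n-i}$. If $0<x<\gd(X)$ and
$0<y<\gd(Y)$, then by (\ref{basic}) it is at least $\kappa x^iy^{n-i}$, with
$\kappa>0$ independent of $i$ and $n$. Hence $\gd(Z)=\gd(X)+\gd(Y)$.
\end{proof}

\begin{bem}\label{comm}
The proposition also holds for semisimple categories of moderate growth with
commutative fusion rules. If $W=L_1\oplus\dots\oplus L_r$, then $W^{\otimes rk}$
has $(rk)!/(k!)^r$ copies of $(L_1\otimes\dots\otimes L_r)^{\otimes k}$ as a direct
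summand, which gives lemma \ref{end}. The rest of the proof only uses
$X\otimes Y\cong Y\otimes X$ and $X^{**}\cong X$.
\end{bem}

\subsection{Weak quasi Hopf algebras}

We allow the algebra $H$ to be profinite, that is an inverse limit of finite
dimensional algebras. Tensor powers of $H$ are completed, structure maps are
continuous, and $\Rep(H)$ consists of the finite dimensional continuous modules.
For finite dimensional $H$ these conventions have no effect.

Let $f,g:H\to H^{\otimes n}$ be multiplicative linear maps. A {\bf quasi
invertible intertwiner} from $f$ to $g$ is an element $t\in g(1)H^{\otimes n}f(1)$
with $tf(h)=g(h)t$ for all $h$, for which there is
$t^{-1}\in f(1)H^{\otimes n}g(1)$ with $t^{-1}t=f(1)$ and $tt^{-1}=g(1)$.

A {\bf weak quasi Hopf algebra} \cite{ms,haring} is a unital algebra $H$ with the
following data. There are a multiplicative, possibly non unital coproduct
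$\Delta$ and a unital homomorphism $\epsilon:H\to\KK$ with
$(\epsilon\otimes\id)\Delta=\id=(\id\otimes\epsilon)\Delta$. There is a quasi
invertible intertwiner $\phi$ from $(\id\otimes\Delta)\Delta$ to
$(\Delta\otimes\id)\Delta$ with $(\id\otimes\epsilon\otimes\id)(\phi)=\Delta(1)$ and
\begin{equation}\label{pent}
(\Delta\otimes\id\otimes\id)(\phi)\,(\id\otimes\id\otimes\Delta)(\phi)
=(\phi\otimes1)\,(\id\otimes\Delta\otimes\id)(\phi)\,(1\otimes\phi).
\end{equation}
Finally there are an anti-automorphism $S$ and invertible elements
$\alpha,\beta$ such that, with summation understood and $\bar\phi=\phi^{-1}$,
\begin{gather}
S(h_{(1)})\alpha h_{(2)}=\epsilon(h)\alpha,\qquad
h_{(1)}\beta S(h_{(2)})=\epsilon(h)\beta,\label{anti1}\\
\bar\phi_1\beta S(\bar\phi_2)\alpha\bar\phi_3=1,\qquad
S(\phi_1)\alpha\phi_2\beta S(\phi_3)=1.\label{anti2}
\end{gather}
If $\Delta(1)=1\otimes1$, then $H$ is a {\bf quasi Hopf algebra}.

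The product of $U$ and $V$ in $\Rep(H)$ is $\Delta(1)(U\otimes_\KK V)$, the
associator is given by $\phi$, and the dual of $U$ is the dual space with the
action through $S$. In particular
\begin{equation}\label{nec}
U\mapsto\dim U\ \text{ is a weak dimension function on }\Rep(H).
\end{equation}
$H$ is {\bf quasitriangular} if it is equipped with a quasi invertible
intertwiner $R$ from $\Delta$ to $\tau\Delta$, where $\tau$ is the flip, such
that $\tau\circ R$ satisfies the hexagon identities in $\Rep(H)$.

\section{Reconstruction Theorems}

Let $F$ be a nondegenerate weak quasi tensor functor on $\kat$ and let
$H=\Nat(F,F)$. As $F$ is exact and faithful, Tannaka duality for abelian
categories \cite[sections 1.10, 1.11]{egno} applies. It says that $H$ is
profinite, that $F$ lifts to an equivalence $G:\kat\to\Rep(H)$, and that
$H^{\otimes n}$ is the algebra of natural endomorphisms of
$F(X_1)\otimes\dots\otimes F(X_n)$. The formulas in the next two lemmas are those
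of \cite{majid,haring}. We check that they do not depend on semisimplicity.

\begin{lemma}\label{bialg}
$H$ carries $\Delta,\epsilon,\phi$ as above such that $G$ is a tensor
equivalence. A braiding $\Psi$ of $\kat$ gives a quasitriangular structure for
which $G$ is braided.
\end{lemma}
\begin{proof}
Put $\Delta(h)_{X,Y}=s_{X,Y}h_{X\otimes Y}c_{X,Y}$ and $\epsilon(h)=h_\one$. Then
$\Delta$ is multiplicative because $cs=\id$, and the counit axioms follow from
the unit conditions on $c$.

For a bracketing $p$ of $n$ factors let $c_p$ and $s_p$ be the corresponding
iterates of $c$ and $s$. Then $c_ps_p=\id$, and the corresponding iterated
coproduct is $h\mapsto s_phc_p$. So
\[
\phi_{X,Y,Z}=s_{(XY)Z}\,c_{X(YZ)},\qquad
\phi^{-1}_{X,Y,Z}=s_{X(YZ)}\,c_{(XY)Z}
\]
define a quasi invertible intertwiner, and $\phi_{X,\one,Z}=\Delta(1)_{X,Z}$.
After cancelling the factors $cs$, both sides of (\ref{pent}) become
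$s_{((WX)Y)Z}\,c_{W(X(YZ))}$.

The map $c_{X,Y}$ restricts to an isomorphism of $H$-modules from
$\Delta(1)(F(X)\otimes F(Y))$ to $F(X\otimes Y)$, and
$c_{(XY)Z}\phi=c_{X(YZ)}$. Thus $G$ is a tensor functor. In the braided case put
$R_{X,Y}=\tau s_{Y,X}F(\Psi_{X,Y})c_{X,Y}$. It has the quasi inverse
$s_{X,Y}F(\Psi_{X,Y}^{-1})c_{Y,X}\tau$, and $\tau\circ R$ is the braiding $\Psi$
transported along $G$.
\end{proof}

\begin{lemma}\label{antipode}
$H$ is a weak quasi Hopf algebra.
\end{lemma}
\begin{proof}
Let $S(h)_X$ be the transpose of $d_X^{-1}h_{X^*}d_X$. This defines an
anti-automorphism, because duality is an anti-equivalence. We identify $F(X)^*$
with $F(X^*)$ by $d_X$, so that $H$ acts on it through $S$. Put
\[
e_X=F(\ev_X)c_{X^*,X},\qquad i_X=s_{X,X^*}F(\coev_X).
\]
Define $\alpha_X,\beta_X$ by $e_X(\xi\otimes t)=\xi(\alpha_Xt)$ and
$i_X(1)=\sum_j\beta_Xt_j\otimes t_j^*$, with dual bases $t_j,t_j^*$. They are
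natural in $X$ because $c,s,d$ are natural. They are invertible on irreducible
objects by nondegeneracy, and hence on all objects.

Naturality of $h$ gives $e_X\Delta(h)=\epsilon(h)e_X$ and
$\Delta(h)i_X=\epsilon(h)i_X$, which is (\ref{anti1}). The first element in
(\ref{anti2}) acts on $F(X)$ as
\begin{align*}
&(\id\otimes e_X)\,\phi^{-1}\,(i_X\otimes\id)\\
&\qquad=(\id\otimes F(\ev_X))\,s_{X,X^*\otimes X}\,c_{X\otimes X^*,X}\,(F(\coev_X)\otimes\id)\\
&\qquad=s_{X,\one}\,F\big((\id\otimes\ev_X)(\coev_X\otimes\id)\big)\,c_{\one,X}=\id.
\end{align*}
The transpose of the second acts as $(e_X\otimes\id)\phi(\id\otimes i_X)$, which
is the identity for the same reason.
\end{proof}

We can now put the pieces together.

\begin{theo}\label{main}
Let $\kat$ be a tensor category.
\begin{enumerate}
\item $\kat$ is tensor equivalent to $\Rep(H)$ for a weak quasi Hopf algebra $H$
if and only if it has a weak dimension function.
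\item If $\kat$ is braided, this happens if and only if $\kat$ has moderate
growth, and also if and only if $\dim\End(X^{\otimes n})$ grows at most
exponentially in $n$ for every $X$.
\item If $\kat$ is braided and of moderate growth, there are a quasitriangular
weak quasi Hopf algebra $H$ and a braided equivalence $G:\kat\to\Rep(H)$ with
\[
\gd(X)\le\dim G(X)\le3\gd(X)\qquad\text{for all }X.
\]
The lower bound holds for every $H$ and $G$. If $\gd$ is integer valued, it is
attained for all $X$ by a quasi Hopf algebra.
\end{enumerate}
\end{theo}
\begin{proof}
Part 1 follows from (\ref{nec}), proposition \ref{functor} and lemmas
\ref{bialg} and \ref{antipode}. Part 2 follows from part 1, (\ref{lower}),
proposition \ref{gd} and lemma \ref{end}. For part 3 apply proposition
\ref{functor} to $D=\gd$ and use (\ref{lower}). If $\gd$ is integer valued no
rounding is needed. Then $c$ is bijective by a dimension count, so
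$\Delta(1)=1\otimes1$.
\end{proof}

The growth condition is not empty: Deligne's semisimple symmetric categories
$\Rep(GL_t)$, $t\in\CC\setminus\ZZ$, do not satisfy it \cite{del07}. On the other
hand, a finite tensor category has the Frobenius--Perron dimension function
\cite[section 4.5]{egno}, and $\Nat(F,F)$ is then finite dimensional. So we
obtain the following, which contains H\"aring's theorem.

\begin{kor}
Every finite tensor category is the representation category of a finite
dimensional weak quasi Hopf algebra in the sense of Mack and Schomerus.
\end{kor}

\subsection{Questions of uniqueness}

As in the semisimple case \cite{haring}, the function $\dim F$ determines
$(H,\Delta,\phi,R)$ up to a twist. Two functors with the same dimensions are
isomorphic by lemma \ref{lift}, so we may consider one functor $F$ with two
structures $(c,s)$ and $(\tilde c,\tilde s)$. Put $T=\tilde sc$ and
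$T^{-1}=s\tilde c$. Cancelling the factors $cs$ gives
$\tilde\Delta(h)=T\Delta(h)T^{-1}$, $\tilde R=T_{21}RT^{-1}$ and
\[
\tilde\phi=(T\otimes1)\,(\Delta\otimes\id)(T)\,\phi\,
(\id\otimes\Delta)(T^{-1})\,(1\otimes T^{-1}).
\]

\section{A Category without Weak Dimension Function}

Consider the rooted tree in which the root $o$ has level $0$ and every node of
level $k$ has $2^{2^k}$ children. It has $2^{2^k-1}$ nodes of level $k$.

\begin{lemma}\label{tower}
Suppose a tensor category contains nonzero objects $A_a,B_a$, indexed by the
nodes, such that for every $a$
\begin{equation}\label{subq}
\bigoplus_{b\text{ child of }a}(A_b\oplus B_b)\quad
\text{is a subquotient of}\quad A_a\otimes B_a.
\end{equation}
Then there is no real function $D$ which is additive on short exact sequences,
is positive on nonzero objects, and satisfies $D(X\otimes Y)\le D(X)D(Y)$.
\end{lemma}
\begin{proof}
Such a function satisfies $D(X)D(X^*)\ge D(\one)\ge1$ for $X\ne0$. The function
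$D(X)+D(X^*)$ has the same three properties, so we may assume $D(X)\ge1$ for
$X\neq0$. Let $P_k\ge1$ be the minimum of $D(A_a)D(B_a)$ over the nodes of level
$k$. By (\ref{subq}) we have $P_k\ge2^{2^k}\sqrt{P_{k+1}}$, that is
\[
2^{-k}\log_2P_k\ge1+2^{-k-1}\log_2P_{k+1}.
\]
Thus $\log_2P_0\ge k$ for all $k$, which is impossible.
\end{proof}

The task is to realize (\ref{subq}) in a category which is rigid and has
moderate growth. We realize the first $N$ levels by comodules over an ordinary
Hopf algebra, bound their lengths independently of $N$, and pass to a limit.
From now on $\KK=\CC$. Until section \ref{limit} we fix $N$ and keep only the
nodes of level at most $N$.

The Hopf algebras are presented by maps which raise or lower a weight. This
method, based on Reedy categories, is used for other universal Hopf algebras by
Raedschelders and Van den Bergh \cite{rvdb}. The argument with leading monomials
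is that of the diamond lemma \cite{bergman}; see \cite{chir} for its use on free
Hopf algebras.

\subsection{A family of Hopf algebras}

For each node $a$ let $V_a$ be a vector space with basis
$p,q,e_1,\dots,e_{2m}$. Here $m=m_a\ge2$ is defined by descending induction on the
level through
\[
m_a-2=2\sum_{b\text{ child of }a}\dim V_b .
\]
For the children $b$ of $a$ and $\varepsilon\in\{0,1\}$ choose injections
$\iota_{b,\varepsilon}:V_b^*\to V_a$ which together map the dual basis vectors
bijectively onto $e_{m+3},\dots,e_{2m}$. Put
\[
P=\sum_{i=1}^me_{i+1}\otimes e_{m+i},\qquad
Q=e_1\otimes e_{m+1}+\sum_{i=1}^me_{i+2}\otimes e_i .
\]
Let $v\in V_a^{\otimes3}$ be the sum of the three cyclic rotations of
$p\otimes P+q\otimes Q$. We regard it as a cyclically invariant trilinear form on
$V_a^*$.

The {\bf letters} at the node $a$ are the symbols $Y_i^a$ and $Z_i^a$ for
$i\in\ZZ$. We omit $a$ when only one node is involved. Put
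\[
V(Y_i^a)=V_a,\qquad V(Z_i^a)=V_a^*,\qquad Z_i^*=Y_i,\qquad Y_i^*=Z_{i+3}.
\]
Then $*$ is a bijection of the set of letters and $x^{**}\ne x$. The
{\bf weight} of $Y_i$ and of $Z_i$ is $3$ if $i\equiv2\pmod3$ and $2$ otherwise.
For a word $w=x_1\cdots x_n$ put $V(w)=V(x_1)\otimes\dots\otimes V(x_n)$ and
$w^*=x_n^*\cdots x_1^*$, so that $V(w^*)=V(w)^*$. The weight of a word is the sum
of the weights of its letters.

We consider the following linear maps, writing $w$ for $V(w)$. Here $i,t\in\ZZ$
and $b$ is a child of $a$.
\[
\begin{array}{lll}
\text{cup}&\emptyset\to xx^*&\text{the canonical tensor},\\
\text{split}&Z_{i+2}\to Y_iY_{i+1}&\xi\mapsto v(\cdot,\cdot,\xi),\\
\text{inclusion}&Z^b_{3t+3+\varepsilon}\to Y^a_{3t+2}&\iota_{b,\varepsilon},\\[2mm]
\text{cap}&x^*x\to\emptyset&\text{the canonical pairing},\\
\text{merge}&Z_{i+2}Z_{i+1}\to Y_i&\xi\otimes\eta\mapsto v(\cdot,\eta,\xi),\\
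\text{projection}&Z^a_{3t+2}\to Y^b_{3t+\varepsilon}&\iota_{b,\varepsilon}^*.
\end{array}
\]
A map of one of the first three kinds, tensored on both sides with identities of
words, is called {\bf raising}. For the last three kinds it is called
{\bf lowering}. Raising maps strictly increase the weight and lowering maps
strictly decrease it. Transposition exchanges the two classes bijectively.

The words and the linear combinations of composites of these maps form a
monoidal category with left and right duals, and $V$ is a strict monoidal functor
from it to $\Vect$. By Tannaka duality \cite{ulbrich,rvdb} the coend of $V$ is a
Hopf algebra with bijective antipode. Its dual algebra consists of the
{\bf compatible families} $h_w\in\End_\CC(V(w))$, meaning those which commute with
all raising and lowering maps. Let $\kat_N$ be the tensor category of its finite
dimensional comodules. The $V(w)$ are objects of $\kat_N$, the maps above are
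morphisms, and every subobject of $V(w)$ is stable under every compatible family.

\subsection{Irreducible objects}

We show that there are many compatible families. The {\bf support} of a raising
map into $w$, or of a lowering map out of $w$, is the set of one or two positions
of $w$ at which it acts.

\begin{lemma}\label{downup}
Let $u$ be a raising map into $w$ and $d$ a lowering map out of $w$. Then $du$ is
an identity or a composite of raising and lowering maps between words of smaller
weight than $w$.
\end{lemma}
\begin{proof}
If the supports are disjoint, the two maps can be applied in the other order.
Splits and inclusions produce only letters $Y$, while merges and projections
consume only letters $Z$. So if the supports meet, then $u$ is a cup or $d$ is a
cap.

A cup and a cap cannot have the same support, since $x^{**}\ne x$. If they share
one position, their composite is an identity. A split followed by a cap on either
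of its outputs is a merge, by cyclic invariance of $v$. An inclusion followed by
a cap on its output equals a projection of the neighbouring letter followed by a
cap at the child node. The remaining cases, a cup followed by a merge or a
projection, are the transposes of these.
\end{proof}

\begin{lemma}\label{syz}
Splits are injective. Let $u:w_u\to w$ run over all raising maps into a word $w$.
Then the kernel of $\bigoplus_uV(w_u)\to V(w)$ is stable under every family $h$
which is defined and compatible on the words of smaller weight than $w$.
\end{lemma}
\begin{proof}
Order the basis of $V_a$ by $p>q>e_1>\dots>e_{2m}$. Order the dual basis in any
way with $e_3^*$ largest. Order the monomial basis of each $V(w)$
lexicographically from the left. The two kinds of cups have the leading monomials
$p\otimes p^*$ and $e_3^*\otimes e_3$. The images of the dual basis vectors under
a split have the following leading monomials, where $1\le i\le m$:
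\[
p^*:\ e_2\otimes e_{m+1},\quad q^*:\ e_1\otimes e_{m+1},\quad
e_{m+i}^*:\ p\otimes e_{i+1},\quad e_i^*:\ q\otimes e_{i+2}.
\]
They are distinct, so splits are injective. All leading coefficients are $1$.

Whenever $uu_1=u'u_1'$ with raising maps $u_1,u_1'$ out of a common word, the
kernel contains the elements $(u_1y,-u_1'y)\in V(w_u)\oplus V(w_{u'})$. Their span
$\Sigma$ is stable under $h$. We show that $\Sigma$ is the whole kernel.

Define the \emph{head} of a monomial basis vector of $\bigoplus_uV(w_u)$ to be
the leading monomial of its image. We claim that two basis vectors with the same
head are congruent modulo $\Sigma$ and basis vectors with smaller heads. Granting
this, the quotient by $\Sigma$ is spanned by basis vectors with distinct heads.
Their images are linearly independent, and the lemma follows.

Let two different basis vectors, belonging to $u$ and $u'$, have the same head.
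The supports cannot be equal. A pair of letters is the target of at most one cup
or split, and the leading monomials listed above are distinct, as are the images
of the basis vectors under the inclusions.

Suppose the supports are disjoint. Let $u$ and $u'$ send the local basis vectors
$f$ and $f'$ to $r$ and $r'$. Up to the unchanged tensor factors, $\Sigma$
contains $(f\otimes r',-r\otimes f')$. This is the difference of our two vectors
plus terms with smaller heads.

Suppose the supports are different and meet. The vectors
$e_{m+3},\dots,e_{2m}$ occur in none of the leading monomials of cups and splits,
so neither map is an inclusion. Thus the second factor of one of these leading
monomials is the first factor of another. The first factors are
$p,q,e_1,e_2,e_3^*$ and the second factors are $p^*,e_2,\dots,e_{m+2}$. As
$m\ge2$, the only possibility is the monomial $p\otimes e_2\otimes e_{m+1}$ on a
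subword $Y_iY_{i+1}Y_{i+2}$, with $u$ and $u'$ both splits. Now the composites
\[
\emptyset\to Z_{i+2}Y_{i+2}\to Y_iY_{i+1}Y_{i+2},\qquad
\emptyset\to Y_iZ_{i+3}\to Y_iY_{i+1}Y_{i+2}
\]
both equal $v$. So $\Sigma$ contains
$(\sum_ff^*\otimes f,-\sum_ff\otimes f^*)$, again up to the unchanged factors. In
each sum exactly one term has the head $p\otimes e_2\otimes e_{m+1}$, namely
$f=e_{m+1}$ in the first and $f=p$ in the second. All other terms have smaller
heads. This proves the claim.
\end{proof}

Let $I(w)\subset V(w)$ be the sum of the images of the raising maps into $w$, and
let $K(w)\subset V(w)$ be the common kernel of the lowering maps out of $w$.

\begin{lemma}\label{extend}
Let $f$ be a linear endomorphism of $V(w)$ which vanishes on $I(w)$ and has its
image in $K(w)$. Then there is a compatible family with $h_w=f$ which vanishes on
all other words of at most the same weight.
\end{lemma}
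\begin{proof}
The prescribed values are compatible. So it suffices to extend a compatible
family $h$ from the words of weight less than $r$ to those of weight $r$. There
are no raising or lowering maps between words of equal weight, so we can treat
each word $w'$ of weight $r$ separately.

By lemma \ref{syz} the rule $g(uy)=u(hy)$ defines an endomorphism $g$ of $I(w')$.
Apply the same lemma to $w'^*$ and the transposed family, and take annihilators.
We find that the image of $V(w')$ in the direct sum of the targets of all its
lowering maps is stable under $h$. This gives an endomorphism $g'$ of
$V(w')/K(w')$. Let $\pi$ be the quotient map. Lemma \ref{downup} gives
$du\,h=h\,du$, which says that $\pi g=g'\pi$ on $I(w')$. Define $h_{w'}$ to be $g$
on $I(w')$ and any lift of $g'\pi$ on a linear complement. It commutes with all
raising maps into $w'$ and all lowering maps out of $w'$.
\end{proof}

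For a letter $x$ we define an object $\bar x$ of $\kat_N$. If $x=Y_{3t+2}$ it is
the quotient of $V(x)$ by the images of the inclusions. If $x=Z_{3t+2}$ it is the
common kernel of the projections. If $x$ has weight $2$ it is $V(x)$. Thus we
have:
\begin{itemize}
\item[(F)] For a letter $z$ at the node $a$, the object $V(z)$ has a filtration
with quotients $\bar z'$. Here $z'$ runs over $z$ itself and, if $z$ has weight
$3$, one letter at the node $b$ for every child $b$ of $a$ and every
$\varepsilon\in\{0,1\}$.
\end{itemize}
For $w=x_1\cdots x_n$ put $\bar w=\bar x_1\otimes\dots\otimes\bar x_n$. Each
$\bar x$ has as basis a part of the basis of $V(x)$. Let
$\sigma:\bar w\to V(w)$ and $\rho:V(w)\to\bar w$ be the coordinate inclusion and
projection. On letters $Y$ the map $\rho$ is a morphism, and on letters $Z$ the
map $\sigma$ is a morphism.

The gap between two adjacent letters $xy$ is called {\bf raising} if $xy$ is the
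target of a cup or split $u$, {\bf lowering} if it is the source of a cap or merge
$d$, and {\bf neutral} otherwise. These cases exclude each other and the map is
unique. Let $z$ be its source, respectively target, which is a letter or the
empty word. Then
\[
\bar u=\rho u:V(z)\to\bar x\otimes\bar y,\qquad
\bar d=d\sigma:\bar x\otimes\bar y\to V(z)
\]
are morphisms of $\kat_N$. For splits and merges this is clear. For cups and caps
they are the coevaluation and evaluation of the barred objects, since
$\overline{x^*}$ is the dual of $\bar x$.

Let $M$ be a set of gaps of $w$, which we call {\bf marked}. Let
$I_M\subset\bar w$ be the sum of the images of the maps
$\id\otimes\bar u\otimes\id$ at the marked raising gaps. Let $K_M\subset\bar w$ be
the common kernel of the maps $\id\otimes\bar d\otimes\id$ at the marked lowering
gaps. Put
\[
E(w,M)=(K_M+I_M)/I_M .
\]
Then $E(w,\emptyset)=\bar w$. If a gap is unmarked, then $E(w,M)$ is the tensor
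product of the corresponding objects for the subwords on its two sides.

\begin{lemma}\label{core}
If all gaps are marked, then $E(w,M)$ is irreducible or zero.
\end{lemma}
\begin{proof}
Every linear endomorphism of $E(w,M)$ is induced by a linear endomorphism $f$ of
$\bar w$ which vanishes on $I_M$ and has its image in $K_M$. Since $\rho$ kills
the images of the inclusions, $\rho(I(w))\subset I_M$. Since the projections kill
the image of $\sigma$, we have $\sigma(K_M)\subset K(w)$. By lemma \ref{extend}
there is a compatible family with $h_w=\sigma f\rho$. It acts on the subquotient
$\bar w$ of $V(w)$ as $\rho h_w\sigma=f$. Hence every subobject of $E(w,M)$ is
stable under all linear endomorphisms.
\end{proof}

\subsection{A uniform bound on lengths}

We estimate lengths by marking the gaps one at a time. The point of the next
lemma is that shortening a word destroys only a bounded number of marks.

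Let $j\notin M$ be a raising or lowering gap between letters $xy$, with $z$ as
above. Write $w=w_1w_2\,xy\,w_3w_4$, where $J=w_2\,xy\,w_3$ is the longest subword
around $xy$ all of whose other inner gaps are marked and of the same type as $j$.
Let $M'$ consist of the marks lying inside one of the four words $w_i$.

\begin{lemma}\label{step}
With this notation
\[
\ell(E(w,M))\le\ell(E(w,M\cup\{j\}))
+\sum_{z'}\ell\big(E(w_1w_2z'w_3w_4,M')\big).
\]
Here $z'$ runs over the letters in {\rm(F)}. If $z$ is empty, the sum has one term,
with $z'$ empty.
\end{lemma}
\begin{proof}
For a subword $w'$ write $E(w')$, $I_{w'}$, $K_{w'}$ for the objects defined by
the marks of $M$ inside it. Let $M_0$ be $M$ without the at most two gaps bounding
$J$. Then $E(w,M_0)=E(w_1)\otimes E(J)\otimes E(w_4)$.

Suppose $j$ is raising. The removed marks are not raising, by maximality of $J$.
So $I_{M_0}=I_M$ and $E(w,M)\subset E(w,M_0)$. The kernel of the surjection
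$E(w,M)\to E(w,M\cup\{j\})$ is therefore contained in the kernel of
$E(w,M_0)\to E(w,M_0\cup\{j\})$, which is
\[
E(w_1)\otimes\big((I_J+I_{\{j\}})/I_J\big)\otimes E(w_4).
\]
The middle factor, formed in $\bar J$, is a quotient of
$E(w_2)\otimes V(z)\otimes E(w_3)$ by means of $\bar u$.

Suppose $j$ is lowering. Then $K_{M_0}=K_M$ and $I_{M_0}\subset I_M$. The cokernel
of the injection $E(w,M\cup\{j\})\to E(w,M)$ is therefore a quotient of
\[
E(w_1)\otimes\big(K_J/(K_J\cap K_{\{j\}})\big)\otimes E(w_4).
\]
The middle factor embeds in $E(w_2)\otimes V(z)\otimes E(w_3)$ by means of
$\bar d$.

In both cases $\ell(E(w,M))-\ell(E(w,M\cup\{j\}))$ is at most the length of
$E(w_1)\otimes E(w_2)\otimes V(z)\otimes E(w_3)\otimes E(w_4)$. Now apply (F).
\end{proof}

\begin{satz}\label{bound}
Let $w$ be a word of $n$ letters of weight $2$ at the root. Then
$\ell(V(w))\le C^n$ in $\kat_N$, where $C=2\cdot11^5$ does not depend on $N$.
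\end{satz}
\begin{proof}
Start with $(w,\emptyset)$, for which $E=V(w)$, and always treat the leftmost
unmarked gap. If it is neutral, mark it; this does not change $E$. Otherwise
branch according to lemma \ref{step}: either mark the gap, or \emph{contract} it,
replacing $xy$ by one of the $z'$ and $M$ by $M'$. Stop when all gaps are marked.
By lemmas \ref{core} and \ref{step}, $\ell(V(w))$ is at most the number of complete
branches.

A contraction shortens the word, so a branch has at most $n$ contractions. A
contraction removes an unmarked gap, and all new unmarked gaps are among the at
most four gaps separating $w_1,w_2,z',w_3,w_4$. So it increases the number of
unmarked gaps by at most $3$. A marking decreases this number by $1$. Hence a
branch has at most $4n$ markings and at most $5n$ steps.

Record each step by one of $11$ symbols. One symbol stands for a neutral gap. For
each of the types raising and lowering there are five symbols, according as the
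gap is marked, or $z'$ is empty, or $z'=z$ is a letter, or $z'$ is at a child node
with $\varepsilon=0$ or with $\varepsilon=1$. We do not record which child is
chosen. By induction the record determines the length of the current word, the
levels of its letters, and the positions and types of its marks. So it determines
where the next step takes place and whether the process has stopped. There are
thus at most $11^{5n}$ records of complete branches.

Fix a record. A branch with this record is determined by the nodes of the letters
occurring in it. Form a graph on the occurrences of letters by joining the two
letters consumed in each contraction to each other and to the letter produced, if
any. This graph depends only on the record. Each letter is consumed at most once.
So in a connected component, following the contractions leads from every letter to
the same last letter or last deleted pair.

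In a contraction the two consumed letters are at the same node, and the letter
produced is at that node or at a child of it. This has two consequences. First,
all nodes in a component lie on the path from the root to the last node of the
component. As their levels are known, they are determined by this last node.
Second, by induction, a letter of level $k$ descends from at least $2^k$ letters
of $w$. If the last nodes of the components have levels $k_1,k_2,\dots$, then
$\sum_i2^{k_i}\le n$. The number of branches with the given record is therefore at
most $\prod_i2^{2^{k_i}-1}\le2^n$.
\end{proof}

\subsection{Passing to the limit}\label{limit}

\begin{theo}\label{counter}
There is a tensor category $\mathcal D$ over $\CC$, generated by one object and
of moderate growth, which has no weak dimension function and whose Grothendieck
ring has no positive character. It is not the representation category of any weak
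quasi Hopf algebra.
\end{theo}
\begin{proof}
Form the ultraproduct of the categories $\kat_N$ along a nonprincipal ultrafilter,
as is done for symmetric categories in \cite{del07,harman}. Its objects are the
sequences $(X_N)$, and its morphism spaces are the ultraproducts of the morphism
spaces. Kernels, cokernels, tensor products and duals are formed termwise, so it
is an abelian monoidal category with left and right duals. It is linear over the
ultrapower of $\CC$. This field is algebraically closed of characteristic zero
and has the cardinality of the continuum, so we may identify it with $\CC$. A
sequence of irreducible objects is irreducible and has only scalar endomorphisms.
A sequence of objects of length at most $r$ has a composition series with at most
$r$ factors of this kind.

For a node $a$ let $A_a$ and $B_a$ be the sequences $V(Y_0^a)$ and $V(Y_1^a)$,
which are defined for all large $N$. Call a tensor product of iterated left and
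right duals of $A_o$ and $B_o$ a \emph{root word}. Let $\mathcal D$ be the full
subcategory of subquotients of finite direct sums of root words. By proposition
\ref{bound} a root word with $n$ factors has length at most $C^n$. Hence
$\mathcal D$ is a tensor category, generated by $A_o\oplus B_o$. If $X$ is a
subquotient of a sum of $r$ root words with at most $k$ factors each, then
$\ell(X^{\otimes n})\le(rC^k)^n$. So $\mathcal D$ has moderate growth.

If $N$ exceeds the level of $a$, the split and the projections give morphisms
\[
\bigoplus_{b\text{ child of }a}\big(V(Y_0^b)\oplus V(Y_1^b)\big)
\twoheadleftarrow V(Z_2^a)\hookrightarrow V(Y_0^a)\otimes V(Y_1^a)
\]
in $\kat_N$. Thus (\ref{subq}) holds in the ultraproduct. By induction on the
level all $A_a$ and $B_a$ belong to $\mathcal D$. Now lemma \ref{tower} and
(\ref{nec}) finish the proof.
\end{proof}

\begin{bem}
Lemma \ref{tower} does not assume $D(X^*)=D(X)$ or $D(\one)=1$. Hence $\mathcal D$
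has no exact faithful functor $F$ to $\Vect$ for which $F(X\otimes Y)$ is a
subquotient of $F(X)\otimes F(Y)$. So the theorem remains true if one drops the
antipode, or admits a separable base algebra as in \cite{eo,hayashi}.
\end{bem}

\begin{bem}
The category $\mathcal D$ is not semisimple, because $A_o^{**}\not\cong A_o$ by
lemma \ref{extend}. We do not know whether every semisimple tensor category of
moderate growth has a weak dimension function. By remark \ref{comm} this is so
when the fusion rules are commutative.
\end{bem}

\end{document}
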